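\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{propA}{Proposition A}
\newtheorem*{thmRV}{Theorem (Ru--Vojta)}
\numberwithin{equation}{subsection}

\def\Disc{\mathrm{Disc}} \def\Res{\mathrm{Res}} \def\Crit{\mathrm{Crit}}
\def\GL{\mathrm{GL}} \def\SL{\mathrm{SL}} \def\Aut{\mathrm{Aut}}
\def\gr{\operatorname{gr}} \def\dd{\mathrm{d}} \def\pr{\mathrm{pr}}
\def\ZZ{\mathbb{Z}} \def\QQ{\mathbb{Q}} \def\CC{\mathbb{C}}
\def\Af{\mathbb{A}} \def\PP{\mathbb{P}} \def\Gm{\mathbb{G}_m} \def\VV{\mathbb{V}}
\def\Oc{\mathcal{O}} \def\Dc{\mathcal{D}} \def\Ec{\mathcal{E}} \def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}} \def\Nc{\mathcal{N}} \def\Pc{\mathcal{P}} \def\Xc{\mathcal{X}}

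\title[Pairs of polynomials with a given discriminant]{Pairs of homogeneous polynomials with a given discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finiteness theorem of Birch and Merriman on binary forms is extended to pairs of homogeneous polynomials in any number of variables. Over any ring of $S$-integers there are, up to a linear change of coordinates, only finitely many pairs of smooth and transversal hypersurfaces $f=0$, $g=0$ of given degrees $d,e\geq 2$. This is the Shafarevich conjecture for normal crossing divisors with two nonlinear components in a projective space. The main geometric step shows that such a pair is determined, up to finitely many possibilities, by the critical values of $f^e/g^d$. In particular, only finitely many classes of pencils with smooth base locus can share the same discriminant.
\end{abstract}

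\maketitle

\section{Introduction}

The discriminant of a system of homogeneous polynomials with integer coefficients is an integer whose prime factors are the primes of bad reduction of its zero locus. Two instances will concern us. For a homogeneous polynomial $f$ in $n$ variables, $\Disc(f)$ vanishes exactly when $V(f)\subset\PP^{n-1}$ is not a smooth hypersurface. For two such polynomials, $\Disc(f,g)$ vanishes exactly when $V(f,g)$ is not smooth of codimension two. Both are polynomials with integer coefficients in the coefficients of $f$ and $g$. Bus\'e and Jouanolou \cite{BJ} developed their theory over arbitrary rings for one polynomial and for $n-1$ polynomials, and the general case is treated in \cite{GKZ,Benoist}. Once the value of a discriminant is well defined, the basic arithmetic question is whether this value determines the system, up to a linear change of coordinates and a finite ambiguity.

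\medskip

For quadratic forms, a positive answer is given by the reduction theory of Lagrange, Gauss and Hermite. For binary forms of arbitrary degree, it is a theorem of Birch and Merriman \cite{BM}. In more variables, the question is known as the Shafarevich conjecture for hypersurfaces and complete intersections \cite{JL}. The case of plane curves follows from the work of Faltings \cite{Fa83}. Cubic surfaces were treated by Scholl \cite{Scholl}, quartic surfaces and cubic fourfolds by Andr\'e \cite{Andre}, and complete intersections of Hodge level at most one by Javanpeykar and Loughran \cite{JL}. In all these cases the cohomology is closely related to that of abelian varieties.

More recently, Lawrence and Venkatesh \cite{LV} showed that the hypersurfaces with good reduction outside a fixed set of primes are not Zariski dense in their parameter space, provided that the dimension and the degree are large. Ellenberg, Lawrence and Venkatesh \cite{ELV} showed that they are sparse. Lawrence and Sawin \cite{LS} obtained finiteness for hypersurfaces in abelian varieties, by twisting the cohomology with characters of the fundamental group.

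\medskip

To pass from non-density to finiteness, one has to deal with every subvariety of the parameter space, however small its monodromy may be. We do this for divisors with two components in a projective space. Our main result (Theorem~\ref{thm:main}) is that \emph{for all $n\geq 3$ and $d,e\geq 2$, and over any ring of $S$-integers, the pairs $(f,g)$ of degrees $d$ and $e$ for which
$$\Disc(f)\,\Disc(g)\,\Disc(f,g)$$
is a unit are finite in number, up to linear changes of coordinates and multiplication by units}. Over $\ZZ$, every nonzero value of this product is attained by finitely many $\GL_n(\ZZ)$-classes. For $n=2$ the corresponding statement is the theorem of Birch and Merriman for the form $fg$, because $\Disc(fg)=\pm\Disc(f)\Disc(g)\Res(f,g)^2$.

Section~\ref{sec:prelim} collects the results that we use. In Section~\ref{sec:crit} we prove that a pair is determined, up to finitely many possibilities, by the critical values of $f^e/g^d$ (Theorem~\ref{thm:rigid}). For $d=e$, this says that the binary form $\Disc(sf+tg)$ determines a pencil with smooth base locus up to a finite ambiguity. This statement is classical for quadrics, and it is an analogue of the finiteness of the Lyashko--Looijenga map \cite{Looijenga}. Hodge theory has been used before to prove the rigidity of Lefschetz pencils \cite{Zhang}. Here the critical points may be arbitrarily degenerate, which is essential for the arithmetic application.

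In Section~\ref{sec:mono} we twist the cohomology by rank one local systems, in the spirit of \cite{LS}. We show that in any family of pairs, the local monodromy along a divisor where the critical values have different orders of magnitude has infinitely many conjugates.

The finiteness theorems are deduced in Section~\ref{sec:finite}. They also cover normal crossing divisors with any number of components, as soon as one component has degree at least $3$ and another one has degree at least $2$. We also show that the complement of the dual of a smooth hypersurface of degree at least $3$ has finitely many integral points. For plane curves, this is a result of Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP}.

The Diophantine input is isolated in an appendix. It follows the strategy of Corvaja and Zannier \cite{CZ} and of Faltings \cite{Fa02}, in which Diophantine approximation is applied on an unramified cover where the divisor at infinity splits. We use the subspace theorem in the form given by Ru and Vojta \cite{RV}.

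\medskip

Our results are not effective, and they do not settle the case of a single hypersurface; see Remark~\ref{rem:single}.

\section{Preliminaries}\label{sec:prelim}

We fix integers $n\geq 3$, $d\geq 2$ and $e\geq 1$ such that $d+e\geq 4$. The letters $f$ and $g$ stand for homogeneous polynomials of degrees $d$ and $e$ in $X_1,\ldots,X_n$, and $\partial_i$ is the partial derivative with respect to $X_i$.

\subsection{Transversal pairs}

\begin{defn} A pair $(f,g)$ with coefficients in a ring $A$ is \emph{transversal} if the subschemes $V(f)$, $V(g)$ and $V(f,g)$ of $\PP^{n-1}_A$ are smooth over $A$, of relative dimensions $n-2$, $n-2$ and $n-3$ respectively.
\end{defn}

The transversal pairs form an open subscheme of an affine space over $\ZZ$. We denote its generic fiber by $U$. It is the affine variety defined by
$$\Disc(f)\,\Disc(g)\,\Disc(f,g)\neq 0,$$
with the convention that $\Disc(g)=1$ if $e=1$. The three factors are invariant under $\SL_n$ and homogeneous in the coefficients of each polynomial. Moreover, $\Disc(f)$ has positive degree in $f$, and $\Disc(f,g)$ has positive degree in $g$ \cite{GKZ,Benoist}. The group
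$$G:=\GL_n\times\Gm\times\Gm$$
acts on $U$ by linear changes of coordinates and by scaling $f$ and $g$.

\subsection{Hodge modules}\label{subsec:hodge}

Hodge modules and variations of Hodge structure are understood to be pure, polarizable and with rational coefficients, on complex algebraic varieties. If $M$ is a Hodge module on a smooth variety $B$, then the graded module $\gr M$ of its Hodge filtration is a graded coherent sheaf on $T^*B$. Its support is the characteristic variety of $M$. We need three facts.

\begin{itemize}
\item[(H1)] The category of Hodge modules is semisimple and stable under external products. Its simple objects are the intermediate extensions of the simple variations of Hodge structure on smooth locally closed subvarieties \cite{Sa88,Sa90}.

\item[(H2)] Let $p:\Xc\to B$ be a projective morphism of smooth varieties. Then $Rp_*\QQ[\dim\Xc]$ is a direct sum of shifts of simple perverse sheaves, and its perverse cohomology in degree $0$ underlies a Hodge module $M$ \cite{Sa88}. Pulling back covectors defines a section of $\Omega^1_\Xc$ on $\Xc\times_BT^*B$. Form its Koszul complex, with the forms of top degree placed in degree $0$. Then, up to a shift of the grading, $\gr M$ is the cohomology in degree $0$ of the derived direct image of this complex on $T^*B$. This is Laumon's formula \cite{Laumon} combined with Saito's strictness theorem; see \cite{PS}.

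\item[(H3)] The global flat sections of a variation of Hodge structure form a constant subvariation \cite{Schmid}. The underlying rational local system is semisimple, and its isotypic components are subvariations \cite{Deligne}.
\end{itemize}

By (H3), the simple constituents of the complex perverse sheaf attached to a simple Hodge module are conjugate under $\Aut(\CC)$. Hence they all have the same singular points. Here a point is called \emph{singular} for a perverse sheaf if the latter is not a shifted local system (possibly zero) near that point.

\subsection{Integral points}\label{subsec:integral}

Let $k\subset\CC$ be a number field, let $S$ be a finite set of places containing the archimedean ones, and let $\Oc_S$ be the ring of $S$-integers. Let $W$ be an affine variety over $k$. A subset $\Sigma\subset W(k)$ is \emph{$S$-integral} if, for every regular function $\varphi$ on $W$, there is $c\in k^*$ such that $c\varphi(\Sigma)\subset\Oc_S$. For instance, the transversal pairs over $\Oc_S$ form an $S$-integral subset of $U(k)$.

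If $W'\to W$ is finite, then the $k$-points of $W'$ above an $S$-integral set $\Sigma$ form an $S$-integral set. If $W'\to W$ is finite and \'etale, then the Chevalley--Weil theorem says that all the points above $\Sigma$ are defined over one and the same number field.

We will also use the $S$-arithmetic form of a theorem of Borel and Harish-Chandra (\cite[\S 8]{Borel}, \cite[\S 5.4]{PR}). In a representation of a reductive group $G$ over $k$, a closed orbit meets a $G(\Oc_S)$-stable $\Oc_S$-lattice in finitely many $G(\Oc_S)$-orbits.

\section{The critical values of a pair}\label{sec:crit}

\subsection{Definition and first properties}

\begin{lem}\label{lem:lines} Let $(f,g)\in U(\CC)$, and let $C\subset\CC^n$ be the cone where $\dd f$ and $\dd g$ are linearly dependent. Then $fg$ does not vanish on $C\setminus\{0\}$, and $C$ contains only finitely many lines.
\end{lem}
\begin{proof} Let $x\in C\setminus\{0\}$. Since $V(f)$ and $V(g)$ are smooth, Euler's identity shows that $\dd f(x)$ and $\dd g(x)$ are nonzero. Thus $\dd f(x)=\lambda\,\dd g(x)$ with $\lambda\neq0$, and Euler's identity gives
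\begin{equation}\label{eq:euler}
d\cdot f(x)=\lambda e\cdot g(x).
\end{equation}
If one of $f(x)$ and $g(x)$ vanished, then both would, and $V(f,g)$ would be singular at $x$. So the projectivization of $C$ misses the hypersurface $V(f)$, and is therefore finite.
\end{proof}

By \eqref{eq:euler}, the lines of $C$ are the zeros of the logarithmic form $e\,\dd f/f-d\,\dd g/g$. This form is a section of the vector bundle $\Omega^1_{\PP^{n-1}}(\log V(fg))$ of rank $n-1$, and it has no zero on $V(fg)$ because its residues are nonzero. Let $\Crit\subset\PP^{n-1}\times U$ be its zero scheme for the universal pair. It is finite over $U$, and it is flat because it is a local complete intersection of the same dimension as $U$. Its degree is the top Chern number of the bundle, namely
$$N=\sum_{i+j=n-1}(d-1)^i(e-1)^j>0.$$

\begin{defn} The \emph{critical values} $c_1,\ldots,c_N$ of a transversal pair are the eigenvalues of the multiplication by the unit $f^e/g^d$ on the corresponding fiber of $\Crit$. We denote by
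$$\rho:U\longrightarrow\Af^{N^2}$$
the morphism given by the coefficients of the monic polynomial whose roots are the $N^2$ ratios $c_i/c_j$.
\end{defn}

The morphism $\rho$ is defined over $\QQ$ and is invariant under $G$.

\subsection{A Koszul complex}\label{subsec:koszul}

Let $T$ be a point or a smooth connected affine curve over $\CC$. Let $(f,g)$ be a transversal pair over $\Oc(T)$, and set $R:=\Oc(T)[X_1,\ldots,X_n]$. Let $\xi,\eta$ be homogeneous coordinates on $\PP^1$, and define $\Lambda\subset\Af^n\times T\times\PP^1$ by the equations
\begin{equation}\label{eq:Lambda}
\xi\,\partial_if+\eta\,\partial_ig=0,\qquad i=1,\ldots,n.
\end{equation}
Over each point of $T$, the scheme $\Lambda$ maps onto $C$, and this map is injective away from the origin. So the fibers of $\Lambda\to T$ have dimension one, and the equations \eqref{eq:Lambda} form a regular sequence. Since $f$ is homogeneous and vanishes on $C$ only at the origin, the map $\Lambda\to\Af^2\times T\times\PP^1$ defined by $(f,g)$ is finite.

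We set
$$J_j:=H^0(\Lambda,\Oc(j)),\qquad J:=\bigoplus_{j\in\ZZ}J_j,$$
and we call $j$ the \emph{degree}. There is a second grading, by \emph{weight}: the $X_i$ have weight $1$, $\xi$ has weight $-d$, $\eta$ has weight $-e$, and $\Oc(T)$ has weight $0$. The equations \eqref{eq:Lambda} have weight $-1$.

\begin{lem}\label{lem:koszul} The following properties hold.
\begin{itemize}
\item[\rm (i)] The ring $J_0$ is a quotient of $R$.
\item[\rm (ii)] All the weights that occur in $J_{-1}$ are at least $d+e-1$.
\item[\rm (iii)] The module $J_1$ is the cokernel of the map
$$R^n\longrightarrow R\xi\oplus R\eta,\qquad(\ell_1,\ldots,\ell_n)\longmapsto\sum_{i=1}^n\ell_i(\xi\,\partial_if+\eta\,\partial_ig).$$
\item[\rm (iv)] This map is injective on $n$-tuples of linear forms.
\end{itemize}
\end{lem}
\begin{proof} The Koszul resolution of $\Oc_\Lambda(j)$ gives a spectral sequence
$$E_1^{-i,q}=\textstyle\bigwedge^iR^n\otimes H^q(\PP^1,\Oc(j-i))\Longrightarrow H^{q-i}(\Lambda,\Oc(j)).$$
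It respects weights if the basis vectors of $R^n$ are given weight $-1$. Only $E^{0,0}$ and $E^{-1,1}$ contribute to $J_j$. The space $H^1(\PP^1,\Oc(-2))$ is spanned by the class of $1/(\xi\eta)$, which has weight $d+e$.

For $j=0$ we have $E_1^{-1,1}=0$, which gives (i). For $j=-1$ we have $E_1^{0,0}=0$, and the weights of $E_1^{-1,1}$ are at least $d+e-1$, which gives (ii). For $j=1$ we have $E_1^{-1,1}=E_1^{-2,1}=0$, which gives (iii).

Finally, for $j=1$ the kernel of the map in (iii) is $E_2^{-1,0}$. As the abutment vanishes in degree $-1$, this kernel is the image of $E_2^{-3,1}$, whose weights are at least $d+e-3>0$. An $n$-tuple of linear forms has weight $0$, and (iv) follows.
\end{proof}

\begin{cor}\label{cor:stab} The group $\SL_n\times\Gm\times\Gm$ acts on $U$ with finite stabilizers. In particular, the orbits of $G$ in $U$ all have the same dimension and are closed.
\end{cor}
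\begin{proof} The invariants $\Disc(f)$ and $\Disc(f,g)$ show that a stabilizer has finite image in $\Gm\times\Gm$. Its intersection with $\SL_n$ has zero Lie algebra by Lemma~\ref{lem:koszul}, (iv). Over $\CC$, the orbits of this group are those of $G$.
\end{proof}

\subsection{The Hodge module of a pair}\label{subsec:module}

We keep the notation of \S\ref{subsec:koszul}. If $T$ is a curve, we assume that it carries a nowhere vanishing vector field $\partial$, and we write $\dot f$ and $\dot g$ for the derivatives of $f$ and $g$ along $\partial$. Let $u,v$ be coordinates on $\Af^2$, and consider
$$\Xc:=\{f=uX_0^d,\ g=vX_0^e\}\subset\PP^n\times\Af^2\times T,\qquad p:\Xc\longrightarrow\Af^2\times T.$$
By transversality, the projective morphism $p$ is smooth along $X_0=0$. On the open set $X_0\neq0$ it is the map $\Af^n\times T\to\Af^2\times T$ given by $(f,g)$. Therefore $\Xc$ is smooth. We denote by $M$ the Hodge module on $\Af^2\times T$ provided by (H2).

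The morphism $p$ is equivariant for the action of $\Gm$ that gives the weights $1,d,e$ to $X_i,u,v$ ($i\geq 1$). Over a point of $T$, the set of its singular values is the image $\Delta\subset\Af^2$ of $C$. It is a finite union of orbits of $\Gm$. On $\Delta\setminus\{0\}$ we have $uv\neq0$, and the values taken there by $u^e/v^d$ are exactly the critical values.

We write a covector on $\Af^2\times T$ as $\xi\,\dd u+\eta\,\dd v+\tau$, with $\tau\in T^*T$.

\begin{prop}\label{prop:gr} Up to a shift of the grading, $J$ is the module of sections of $\gr M$ over the open set $(\xi,\eta)\neq(0,0)$. The functions $u$ and $v$ act on it by multiplication by $f$ and $g$. If $T$ is a curve, the symbol $\theta$ of $\partial$ acts by multiplication by $-(\xi\dot f+\eta\dot g)$.
\end{prop}
\begin{proof} We apply (H2) over this open set. There, the section of $\Omega^1_\Xc$ has no zero on $X_0=0$. On $X_0\neq0$, its zero scheme is given by the equations \eqref{eq:Lambda}, together with $\tau(\partial)+\xi\dot f+\eta\dot g=0$ if $T$ is a curve. This zero scheme is the $\Gm$-torsor over $\Lambda$ attached to $\Oc(-1)$, whose ring of functions is $J$. It has the expected codimension, so the Koszul complex resolves the restriction of $\omega_\Xc$ to it, and this restriction is trivial. Finally, it is finite over the open set under consideration, so there are no higher direct images.
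\end{proof}

\subsection{Rigidity}

\begin{lem}\label{lem:adjoint} Assume that $T$ is a curve and that the critical values are constant on $T$. After shrinking $T$, there is a $\CC[\xi,\eta]$-linear map $\theta':J\to J$ of degree $-1$ such that $\theta\theta'\theta=\theta$.
\end{lem}
\begin{proof} The curves $u^e=c_iv^d$ do not depend on the point of $T$. We stratify $\Af^2$ by the complement of their union and by the finitely many orbits of $\Gm$ that they contain. The morphism $p$ is smooth above the product of the open stratum with $T$. By equivariance, after shrinking $T$, the cohomology sheaves of $Rp_*\QQ$ are locally constant on $B\times T$ for every stratum $B$. By (H1) and (H2), each simple summand $M'$ of $M$ is therefore the intermediate extension of a variation of Hodge structure $\VV$ on some $B\times T$.

Fix $t_0\in T$, and let $\VV_t$ be the restriction of $\VV$ to $B\times\{t\}$. By (H3), the spaces of flat homomorphisms $\VV_{t_0}\to\VV_t$ form a variation of Hodge structure $\Ec$ on $T$, and evaluation is a morphism of variations $\VV_{t_0}\boxtimes\Ec\to\VV$. This morphism is surjective, because the local systems $\VV_t$ are all isomorphic. Hence it splits. It follows that $M'$ is a direct summand of $M_0\boxtimes\Ec$, where $M_0$ is the intermediate extension of $\VV_{t_0}$ to $\Af^2$.

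On $\gr(M_0\boxtimes\Ec)=\gr M_0\boxtimes\gr\Ec$, the symbol $\theta$ acts as $1\otimes\theta_\Ec$, where $\theta_\Ec$ is an $\Oc_T$-linear endomorphism of $\gr\Ec$ of degree $1$. After shrinking $T$, its kernel and its image are graded direct summands. So there is an $\Oc_T$-linear endomorphism $\theta'_\Ec$ of degree $-1$ with $\theta_\Ec\theta'_\Ec\theta_\Ec=\theta_\Ec$.

We define $\theta'$ on $\gr M'$ by composing $1\otimes\theta'_\Ec$ with the inclusion of this summand and the projection onto it. Both of these commute with $\xi$, $\eta$ and $\theta$. Thus $\theta'$ is $\CC[\xi,\eta]$-linear and satisfies $\theta\theta'\theta=\theta$. Summing over the simple summands, we get such an operator on $\gr M$. Being $\CC[\xi,\eta]$-linear, it acts on the localizations at $\xi$, $\eta$ and $\xi\eta$, and hence on $J$ by Proposition~\ref{prop:gr}.
\end{proof}

\begin{prop}\label{prop:rigid} Assume that $T$ is a curve and that the critical values are constant on $T$. Assume also that $e\geq2$ or that $\dot f=0$. After shrinking $T$, there are linear forms $\ell_1,\ldots,\ell_n\in R$ such that
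$$\dot f=\sum_{i=1}^n\ell_i\,\partial_if,\qquad\dot g=\sum_{i=1}^n\ell_i\,\partial_ig.$$
\end{prop}
\begin{proof} We apply Lemma~\ref{lem:adjoint} to $1\in J_0$ and get
\begin{equation}\label{eq:key}
\theta(1)=\theta\theta'\theta(1)=-\theta\bigl(\xi\,\theta'(\dot f)+\eta\,\theta'(\dot g)\bigr).
\end{equation}
The elements $\theta'(\dot f)$ and $\theta'(\dot g)$ belong to $J_{-1}$. By Lemma~\ref{lem:koszul}, (ii), the weights in $\xi J_{-1}$ are at least $e-1$, and those in $\eta J_{-1}$ are at least $d-1$. Since $\theta$ preserves weights, our assumption implies that the right-hand side of \eqref{eq:key} is a sum of terms of positive weight. The left-hand side has weight $0$. Therefore $\xi\dot f+\eta\dot g=0$ in $J_1$, and we conclude by taking the part of weight $0$ in Lemma~\ref{lem:koszul}, (iii).
\end{proof}

\begin{thm}\label{thm:rigid} Over $\CC$, the morphism $\rho$ has the following properties.
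\begin{itemize}
\item[\rm (i)] If $d,e\geq2$, then every fiber of $\rho$ is a finite union of orbits of $G$.
\item[\rm (ii)] If $d\geq3$ and $f$ is fixed, then every fiber of $g\mapsto\rho(f,g)$ is finite up to scaling $g$.
\end{itemize}
\end{thm}
\begin{proof} An irreducible component of a fiber of $\rho$ is stable under $G$. Suppose that it is not a single orbit. By Corollary~\ref{cor:stab}, its dimension exceeds that of the orbits, and their tangent spaces form a vector bundle. So it contains a smooth affine curve $T$ that is nowhere tangent to an orbit.

Replacing $T$ by a finite \'etale cover of an open subset, we may assume that the $c_i$ are regular functions on $T$ and that $c_1$ has a $d$-th root. The ratios $c_i/c_1$ are constant. Hence the critical values become constant when $g$ is replaced by $c_1^{1/d}g$. This substitution does not affect tangency to the orbits, so Proposition~\ref{prop:rigid} gives a contradiction. This proves (i).

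For (ii), the same argument applies with $\dot f=0$ and with the group $\Gm$ that scales $g$. The $\partial_if$ form a regular sequence of degree $d-1\geq2$, so the relation $\sum\ell_i\,\partial_if=0$ forces all the $\ell_i$ to vanish. Thus $\dot g=0$ after the substitution, which is again a contradiction.
\end{proof}

\begin{cor}\label{cor:pencil} Let $d\geq2$. Up to projective equivalence, there are only finitely many complex pencils $sf+tg$ of degree $d$ whose base locus is smooth of codimension two and for which $\Disc(sf+tg)$ is a given binary form.
\end{cor}
\begin{proof} By Bertini's theorem, we may assume that the binary form is nonzero. After a linear substitution in $(s,t)$, it does not vanish at $(1,0)$ or $(0,1)$, so that $(f,g)$ is transversal. By \eqref{eq:euler}, the critical values are the $d$-th powers of the roots $y$ of $\Disc(f-yg)$. This leaves finitely many possibilities for $\rho(f,g)$.
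\end{proof}

\section{The monodromy of a family of pairs}\label{sec:mono}

In this section, perverse sheaves have complex coefficients. For a transversal pair over a smooth variety $Z$, the equations of \S\ref{subsec:module} with $(u,v)=(y,1)$ define a projective morphism
$$p_1:\{f=yX_0^d,\ g=X_0^e\}\longrightarrow\Af^1\times Z.$$
Its source is smooth, and $p_1$ is smooth above the points where $y^e$ is not a critical value.

\subsection{A constituent that detects all the critical values}

\begin{prop}\label{prop:simple} Assume that $Z$ is a point. Then $Rp_{1*}\CC$ has a simple perverse constituent $P_1$ such that every critical value is equal to $y^e$ for some singular point $y$ of $P_1$.
\end{prop}
\begin{proof} We use \S\ref{subsec:module} with $T$ a point. A decomposition of $M$ into simple Hodge modules decomposes the $\CC[u,v]$-module $J_0$, by Proposition~\ref{prop:gr}. Write $1\in J_0$ as the sum of its components. By Lemma~\ref{lem:koszul}, (i), the component in some simple summand $M'$ is the class of a polynomial $h$ with $h(0)\neq0$.

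We claim that $M'$ is singular at every point of $\Delta$. Let $\varphi\in\CC[u,v]$ vanish at all the singular points of $M'$. Where $\varphi\neq0$, the characteristic variety of $M'$ lies in the zero section. So $\varphi(f,g)^mh=0$ in $J_0$ for some $m$, and this polynomial vanishes on $C$. But $h$ does not vanish identically on any line of $C$. Hence $\varphi$ vanishes on $\Delta$, which proves the claim. By \S\ref{subsec:hodge}, we obtain a simple constituent $P$ of $Rp_*\CC$ that is singular at every point of $\Delta$.

Now consider the Galois \'etale cover
$$q:\Gm\times\Af^1\longrightarrow\{v\neq0\},\qquad(\lambda,y)\longmapsto(\lambda^dy,\lambda^e).$$
Its group consists of the maps $(\lambda,y)\mapsto(\zeta\lambda,\zeta^{-d}y)$ with $\zeta^e=1$, and these preserve $y^e$. By equivariance, $q^*Rp_*\CC$ is the pull-back of $Rp_{1*}\CC$ under the second projection. So every simple constituent of $q^*P$ is, up to a shift, the pull-back of a simple constituent of $Rp_{1*}\CC$. Since $P$ is simple, the Galois group permutes the constituents of $q^*P$ transitively. Their singular points together cover $q^{-1}(\Delta)$. Any one of them therefore yields the required $P_1$.
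\end{proof}

\subsection{Mellin transforms}

Let $Z$ be a smooth connected complex variety and let $w$ be a divisorial valuation of $\CC(Z)$. Some dense open subset of $Z$ has a smooth partial compactification in which $w$ is the order along a smooth boundary divisor. A small loop around this divisor defines the \emph{local monodromy} $\gamma_w\in\pi_1(Z)$, up to conjugacy.

For $a\in\CC$, let $L_a$ be the local system of rank one on $\Gm$ with monodromy $\exp(2\pi ia)$. We denote by $\pr:\Gm\times Z\to Z$ the projection. The second half of the next proof uses the algebraic Mellin transform of Loeser and Sabbah \cite{LoSa}; for the Riemann--Hilbert correspondence we refer to \cite{HTT}.

\begin{lem}\label{lem:mellin} Assume that $Z$ is affine, and let $y_1,\ldots,y_r$ be units on $Z$ with disjoint graphs. Let $\Pc$ be a simple perverse sheaf on $\Gm\times Z$ that is singular along each graph, and whose cohomology is locally constant on each graph and on their complement. Consider the local system
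$$\Hc_a(\Pc):=\bigoplus_jR^j\pr_!(\Pc\otimes L_a)$$
on $Z$. Assume that the integers $m_i:=w(y_i)$ are not all equal. Then, for all $a$ outside a countable set, $\gamma_w$ is not central in the monodromy group of $\Hc_a(\Pc)$.
\end{lem}
\begin{proof} We first determine the eigenvalues of $\gamma_w$. Represent $\gamma_w$ by a small circle $|t|=\varepsilon$ in a disc transversal to the divisor at a general point. On this disc, $y_i=t^{m_i}(\alpha_i+O(t))$ with $\alpha_i\neq0$. Fix $\kappa>1$ such that $\kappa^{-1}<|\alpha_i|<\kappa$ for all $i$. For each $m\in\{m_1,\ldots,m_r\}$, set
$$A_m(t):=\{y\in\CC:\kappa^{-1}<|y/t^m|<\kappa\}.$$
For small $\varepsilon$ these annuli are disjoint, and $A_m(t)$ contains exactly the $y_i$ with $m_i=m$.

Each component of their complement in $\Gm$ is the product of a circle and an interval, on which the fiber $\Pc_t$ is a shifted local system. For $a$ outside a countable set, the monodromy of $\Pc_t\otimes L_a$ along these circles does not have the eigenvalue $1$. Then these components have no cohomology, with or without supports, and we get a decomposition compatible with $\gamma_w$:
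\begin{equation}\label{eq:annuli}
\Hc_a(\Pc)_t=\bigoplus_mH^*_c(A_m(t),\Pc_t\otimes L_a).
\end{equation}
No summand is zero. Indeed, up to sign, its Euler characteristic is the sum of the dimensions of the vanishing cycles of $\Pc_t$ in $A_m(t)$.

The substitution $y=t^my'$ turns $A_m(t)$ into a fixed annulus $A$. It shows that $\gamma_w$ acts on the $m$-th summand as $\exp(2\pi ima)$ times the monodromy of $H^*_c(A,\Pc_t\otimes L_a)$, where $L_a$ is now taken in the variable $y'$. The singular points stay in the interior of small disjoint closed discs centered at the $\alpha_i$. On these discs $L_a$ is trivial, so the monodromy on their cohomology does not depend on $a$. On the complement of the discs, the loop in $t$ acts through an automorphism of the local system underlying $\Pc_t$, and this automorphism does not depend on $a$ either.

By the long exact sequence for the discs and their complement, there is a finite set $\Xi\subset\CC$, independent of $a$, such that the eigenvalues of $\gamma_w$ on the $m$-th summand of \eqref{eq:annuli} belong to
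\begin{equation}\label{eq:eigen}
\exp\bigl(2\pi i(ma+\Xi)\bigr).
\end{equation}

\medskip

We now use the simplicity of $\Pc$. Choose a countable algebraically closed field $k_0\subset\CC$ that contains $\Xi$, and over which $Z$, $w$ and the regular holonomic $\Dc$-module attached to $\Pc$ are defined. Let $\Nc$ be the module of global sections of this model. It is simple over the ring generated by $\Dc(Z_{k_0})$, $y^{\pm1}$ and $y\partial_y$.

Assume in addition that $a$ is transcendental over $k_0$. For the values of $a$ that we consider, $R\pr_!$ and $R\pr_*$ agree on $\Pc\otimes L_a$. With a suitable sign in $s:=\pm y\partial_y$, this direct image corresponds to the two-term complex given by the operator $s-a$ on $\Nc\otimes_{k_0}\CC$. This operator is injective, since the eigenvalues of an operator defined over $k_0$ are algebraic over $k_0$. So $\Hc_a(\Pc)$ corresponds to the regular connection
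$$\Nc_a:=\Nc(s)\otimes_{k_0(s)}\CC,\qquad\text{where}\quad\Nc(s):=\Nc\otimes_{k_0[s]}k_0(s)$$
and where $s$ is sent to $a$.

Suppose that $\gamma_w$ is central. Then its generalized eigenspaces are local subsystems. The sets $ma+k_0$ are pairwise disjoint and stable under translation by $\ZZ$. So by \eqref{eq:eigen}, the decomposition \eqref{eq:annuli} comes from a decomposition into nonzero subconnections
$$\Nc_a=\bigoplus_m\Nc_a^{(m)}.$$
Here $\Nc_a^{(m)}$ is the largest subconnection whose exponents along $w$ lie in $ma+k_0$. This description is algebraic, because the exponents are, up to a sign convention, the eigenvalues of the residue on a logarithmic lattice. Consequently, if $\sigma\in\Aut(\CC/k_0)$ satisfies $\sigma(a)-a\in\ZZ$, then $\Nc_a^{(m)}$ is preserved by every $\sigma$-semilinear bijection of $\Nc_a$ that commutes with $\Dc(Z_{k_0})$.

We apply this remark twice. First, it applies to $1\otimes\sigma$ for all $\sigma\in\Aut(\CC/k_0(a))$. Hence $\Nc_a^{(m)}$ descends to a $k_0(s)$-subspace $\Nc^{(m)}$ of $\Nc(s)$, which is stable under $\Dc(Z_{k_0})$. Second, multiplication by $y$ is a bijection of $\Nc(s)$ that is semilinear with respect to a translation $s\mapsto s\pm1$. Extend this translation to an automorphism $\sigma$ of $\CC$. The remark applies to $y\otimes\sigma$ and to its inverse, so $\Nc^{(m)}$ is stable under $y^{\pm1}$.

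The preimage of $\Nc^{(m)}$ in $\Nc$ is thus a nonzero submodule, and it must be all of $\Nc$. It follows that $\Nc^{(m)}=\Nc(s)$ for every $m$. This is absurd, because $m$ takes at least two values.
\end{proof}

\subsection{The twisted cohomology of a pair}

For $a\in\CC\setminus\ZZ$ and $(f,g)\in U(\CC)$, we set
$$(\Hc_a)_{(f,g)}:=H^*_c\bigl(\{x\in\CC^n:g(x)=1,\ f(x)\neq0\},\,f^*L_a\bigr).$$
The variety in this formula is a finite \'etale cover of $\PP^{n-1}\setminus V(fg)$. Since $V(fg)$ is a relative normal crossing divisor over $U$, these varieties form a topological fiber bundle. Hence $\Hc_a$ is a local system on the whole of $U(\CC)$, including the points where critical values collide.

\begin{thm}\label{thm:mono} Let $Z\to U$ be a morphism from a smooth connected complex variety, and let $w$ be a divisorial valuation of $\CC(Z)$ at which some coordinate of $\rho$ has a pole. Then, for all $a$ outside a countable set, $\gamma_w$ has infinitely many conjugates in the monodromy group of $\Hc_a$ on $Z$.
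\end{thm}
\begin{proof} Suppose that $\gamma_w$ has finitely many conjugates. Then it becomes central on the finite \'etale cover of $Z$ defined by the kernel of the action on these conjugates, in the sense that the local monodromy at any extension of $w$ is central there. As $Z$ has only countably many finite \'etale covers, it suffices to prove that $\gamma_w$ is not central for $a$ outside a countable set.

For this purpose, we may replace $Z$ by a connected finite \'etale cover of an affine open subset, and $w$ by an extension. We may thus assume that the distinct $e$-th roots of the critical values are units on $Z$ with disjoint graphs. We may also assume that the cohomology of $Rp_{1*}\CC$ is locally constant on these graphs, as it is on their complement.

By the decomposition theorem, $Rp_{1*}\CC$ is a sum of shifts of simple perverse sheaves on $\Af^1\times Z$. Applying Proposition~\ref{prop:simple} at one point of $Z$, we find a summand $\Pc$ that is singular along the graphs of certain units $y_1,\ldots,y_r$, and nowhere else, such that every critical value is one of the $y_i^e$. Since $\rho$ has a pole at $w$, the critical values do not all have the same valuation. Therefore the $w(y_i)$ are not all equal.

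Above a point of $Z$, the variety $p_1^{-1}(\Gm)$ is the disjoint union of $\{g=1,\ f\neq0\}$ and of $V(f,g)\times\Gm$. The latter has no cohomology with coefficients in $L_a$. Hence $\Hc_a(\Pc)$ is a direct summand of $\Hc_a$ on $Z$, and Lemma~\ref{lem:mellin} concludes the proof.
\end{proof}

\section{Pairs with a given discriminant}\label{sec:finite}

We return to the notation of \S\ref{subsec:integral}.

\subsection{Finiteness of the ratios of critical values}

\begin{prop}\label{prop:rhofinite} Let $H$ be either $\SL_n$ or the trivial group. Let $U'\subset U_k$ be a closed $H$-stable subvariety on which every geometric fiber of $\rho$ is a finite union of orbits of $H$. Then $\rho$ takes finitely many values on every $S$-integral subset $\Sigma\subset U'(k)$.
\end{prop}
\begin{proof} The set $H(\Oc_S)\Sigma$ is again $S$-integral, and $H(\Oc_S)$ is Zariski dense in $H$. So we may assume that the irreducible components of the Zariski closure of $\Sigma$ are stable under $H$. Suppose that $\rho$ is not constant on one of them, and let $W$ be its normalization. Then $W$ has a dense $S$-integral subset, and in particular it is geometrically irreducible. We will show that this contradicts Proposition A of the appendix, whose notation we adopt.

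The group $H$ acts on $W$ with finite stabilizers, by Corollary~\ref{cor:stab}. A fiber of $W_Z\to Z$ is irreducible and is a finite union of orbits, so it is a single orbit. Since $H(\CC)$ is simply connected, this fiber has finite fundamental group. Thus condition (i) of Proposition A holds for every local system.

Choose a smooth irreducible subvariety $Z'\subset W_Z$ that is finite and \'etale over a dense open subset of $Z$. For each polar component $E_i$, choose a divisorial valuation $w_i$ of $\CC(Z')$ above it. By Theorem~\ref{thm:mono}, there is a value of $a$ such that every $\gamma_{w_i}$ has infinitely many conjugates in the monodromy group of $\Hc_a$ on $Z'$. The same is then true in the monodromy group $\Gamma$ of $\Hc_a$ on $W$, and in its quotient by the finite group $\Phi$. In $\Gamma/\Phi$, the element $\gamma_{w_i}$ is conjugate to a power of $\gamma_i$. Hence $\gamma_i$ has infinitely many conjugates, which is condition (ii).
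\end{proof}

\subsection{Two hypersurfaces}

\begin{thm}\label{thm:main} Let $n\geq3$ and $d,e\geq2$. Every $S$-integral subset of $U(k)$ is contained in finitely many orbits of $G(\Oc_S)$. In particular, there are only finitely many transversal pairs of degrees $d,e$ over $\Oc_S$, up to $\GL_n(\Oc_S)$ and multiplication of $f$ and $g$ by units.
\end{thm}
\begin{proof} Let $\Sigma\subset U(k)$ be $S$-integral. We first prove that $\rho(\Sigma)$ is finite, and for this we may enlarge $k$ and $S$. So we may assume that $\Disc(f)$ and $\Disc(f,g)$ are $S$-units on $\Sigma$. The group of $S$-units is finitely generated, so its roots of any fixed order lie in one number field. After a finite extension of $k$, we may therefore scale $f$ and $g$ by $S$-units so that $\Sigma$ lies in
$$U':=\{(f,g)\in U:\Disc(f)=\Disc(f,g)=1\}.$$
This changes neither $\rho(\Sigma)$ nor the $S$-integrality of $\Sigma$. An orbit of $G$ meets $U'$ in finitely many orbits of $\SL_n$. By Theorem~\ref{thm:rigid}, (i), Proposition~\ref{prop:rhofinite} applies with $H=\SL_n$, and $\rho(\Sigma)$ is finite.

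We come back to the original $k$, $S$ and $\Sigma$. By Theorem~\ref{thm:rigid}, (i) again, $\Sigma$ lies in finitely many geometric orbits of $G$, and these are closed in $U$ by Corollary~\ref{cor:stab}. Taking the inverse of the product of the three discriminants as an additional coordinate, we embed $U$ as a closed subvariety of a representation of $G$. The set $\Sigma$ lies in a $G(\Oc_S)$-stable $\Oc_S$-lattice of this representation. The theorem of Borel and Harish-Chandra concludes the proof.
\end{proof}

Taking $k=\QQ$ and $\Oc_S=\ZZ$, we get the following analogue of \cite{BM}.

\begin{cor} Let $n\geq3$ and $d,e\geq2$, and let $D$ be a nonzero integer. The pairs $(f,g)$ with integer coefficients such that $\Disc(f)\Disc(g)\Disc(f,g)=D$ form finitely many orbits under $\GL_n(\ZZ)$.
\end{cor}

\subsection{Normal crossing divisors}

\begin{thm}\label{thm:fixed} Let $n\geq3$, $d\geq3$ and $e\geq1$, and fix $f$ with coefficients in $\Oc_S$. Up to multiplication by units, there are only finitely many $g$ of degree $e$ such that $(f,g)$ is transversal over $\Oc_S$.
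\end{thm}
\begin{proof} As above, after a finite extension of $k$ we can scale $g$ by $S$-units so that $\Disc(f,g)=1$. Let $U'$ be the variety of the transversal pairs with first member $f$ and with $\Disc(f,g)=1$. By Theorem~\ref{thm:rigid}, (ii), the fibers of $\rho$ on $U'$ are finite. Proposition~\ref{prop:rhofinite} with $H$ trivial shows that there are finitely many $g$ up to scalars. The coefficients of each $g$ generate the unit ideal of $\Oc_S$, so two proportional solutions differ by a unit.
\end{proof}

For $e=1$, this says that the complement of the dual hypersurface of $V(f)$ has finitely many $S$-integral points.

\begin{cor} Let $n\geq3$ and $r\geq 2$, and let $d_1,\ldots,d_r$ be positive integers with $d_1\geq3$ and $d_2\geq2$. Up to $\GL_n(\Oc_S)$, there are only finitely many relative simple normal crossing divisors $V(f_1)+\cdots+V(f_r)$ in $\PP^{n-1}_{\Oc_S}$ with $\deg f_i=d_i$.
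\end{cor}
\begin{proof} Theorem~\ref{thm:main}, applied to $(f_1,f_2)$, leaves finitely many possibilities for $V(f_1)$ up to $\GL_n(\Oc_S)$. For each of them, Theorem~\ref{thm:fixed} leaves finitely many possibilities for the other components.
\end{proof}

\begin{rem}\label{rem:single} The assumption $e\geq2$ in Theorem~\ref{thm:rigid}, {\rm (i)} cannot be removed. Let $h(X_1,\ldots,X_{n-1})$ define a smooth hypersurface of degree $d\geq3$. Then the pair $(h+X_n^d,X_n)$ is transversal, and all its critical values are equal to $1$, whatever $h$ is. These pairs also show that Theorem~\ref{thm:main} for $e=1$ would imply the Shafarevich conjecture for a single hypersurface in $n-1$ variables. That conjecture remains open.
\end{rem}

\appendix

\section*{Appendix - A consequence of the theorem of Ru and Vojta}

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We denote by $h_\Lc$ the height attached to a line bundle $\Lc$, and by $m_S(\cdot,D)$ the sum over $S$ of the local heights attached to a divisor $D$. Both are normalized so as to be invariant under extensions of $k$. For an ample line bundle $\Lc$ and an effective Cartier divisor $D$ on a projective variety, set
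$$\beta(\Lc,D):=\liminf_{m\to\infty}\frac{\sum_{l\geq1}h^0(\Lc^m(-lD))}{m\,h^0(\Lc^m)}.$$
Effective Cartier divisors \emph{intersect properly} if, at every point, the local equations of those passing through it form a regular sequence. The following statement is contained in the General Theorem of \cite{RV}.

\begin{thmRV} Let $D_1,\ldots,D_q$ be effective Cartier divisors that intersect properly on a projective variety $Y$ over $k$, and let $\Lc$ be ample. Assume that $\beta(\Lc,D_j)\geq\beta>0$ for all $j$. Then, for every $\varepsilon>0$, the inequality
$$m_S(y,D_1+\cdots+D_q)\leq(\beta^{-1}+\varepsilon)\,h_\Lc(y)$$
holds for all $y\in Y(k)$ outside a proper closed subset.
\end{thmRV}

Let $W$ be a normal and geometrically irreducible affine variety over $k$, and let $\rho:W\to\Af^r$ be a nonconstant morphism. Let $Z_0$ be the normalization of the closure of $\rho(W)$ in the function field of $W$. Then $\rho$ factors as $W\to Z_0\to\Af^r$. The first map has a geometrically irreducible generic fiber, and the second one is finite.

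Choose a smooth dense open subset $Z\subset Z_0$ such that its preimage $W_Z\to Z$ is smooth and is a topological fiber bundle with connected fibers. Choose a smooth projective compactification $\overline Z$ of $Z$ whose boundary has simple normal crossings and on which $\rho$ extends to a morphism to $\PP^r$. We write $\sum n_iE_i$, with $n_i>0$, for the pull-back of the hyperplane at infinity, and we call the $E_i$ the \emph{polar components}. After a finite extension of $k$, they are geometrically irreducible.

Suppose given a complex local system on $W(\CC)$, with monodromy group $\Gamma$. Since $W$ is normal, $\pi_1(W_Z)$ maps onto $\Gamma$. The fundamental group of a fiber of $W_Z\to Z$ therefore maps onto a normal subgroup $\Phi\subset\Gamma$, and $\pi_1(Z)$ maps onto $\Gamma/\Phi$. We denote by $\gamma_i\in\Gamma/\Phi$ the local monodromy around $E_i$.

\begin{propA} Assume that
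\begin{itemize}
\item[\rm (i)] the group $\Phi$ is finite,
\item[\rm (ii)] every $\gamma_i$ has infinitely many conjugates in $\Gamma/\Phi$.
\end{itemize}
Then no $S$-integral subset of $W(k)$ is Zariski dense.
\end{propA}
\begin{proof} Suppose that $\Sigma$ is a dense $S$-integral subset. Let $\Sigma_Z\subset Z(k)$ be the image of $\Sigma\cap W_Z$; it is dense in $Z$. Set $\delta:=\dim Z\geq1$ and $E:=\sum E_i$. Fix a very ample divisor $L$ on $\overline Z$ such that all the $L+E_i$ are very ample.

The divisor $\sum n_iE_i$ is big, because $\rho$ is generically finite on $\overline Z$. The coordinates of $\rho$ have bounded denominators on $\Sigma_Z$, so on this set the height attached to $\sum n_iE_i$ is $\sum n_i\,m_S(\cdot,E_i)+O(1)$. Hence there is a constant $c>0$ such that
\begin{equation}\label{eq:lower}
h_L(z)\leq c\,m_S(z,E)+O(1)
\end{equation}
for all $z\in\Sigma_Z$ outside a proper closed subset. We fix an integer $b>3c$, and then an integer $\mu$ such that
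\begin{equation}\label{eq:mu}
\mu\,(L^\delta)>2\delta\,b(1+b)^{\delta-1}(L^{\delta-1}\cdot E_i)\quad\text{for all }i.
\end{equation}

\medskip

We now construct a cover. The group $\Gamma$ is linear and finitely generated, hence residually finite. By (i), so is $\Gamma/\Phi$. By (ii), the latter has a finite quotient $Q$ in which every $\gamma_i$ has at least $\mu$ conjugates. Let $\pi:Y\to\overline Z$ be the normalization of $\overline Z$ in the corresponding Galois cover of $Z$.

The pull-back of this cover to $W_Z$ extends to a finite \'etale cover of $W$, because $Q$ is a quotient of $\pi_1(W)$. Both covers are defined over a number field. By the Chevalley--Weil theorem, after a finite extension of $k$, every point of $\Sigma_Z$ lifts to $Y(k)$.

Since the branch locus of $\pi$ has normal crossings, $Y$ is locally the quotient of a Kummer cover of a polydisc by a finite group. It follows that $Y$ is Cohen--Macaulay, that $\pi$ is flat, and that $\pi^{-1}(E_i)$ is locally irreducible. So the irreducible components of $\pi^{-1}(E_i)$ are disjoint. The group $Q$ permutes them transitively, and the stabilizer of a component centralizes its inertia group, which is generated by a conjugate of $\gamma_i$. After enlarging $k$ again, we can therefore write
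$$\pi^*E_i=E_{i,1}+\cdots+E_{i,\mu_i},\qquad\mu_i\geq\mu,$$
where the $E_{i,j}$ are disjoint effective Cartier divisors that are conjugate under $Q$. As $\pi$ is flat, the whole family of the $E_{i,j}$ intersects properly.

\medskip

Next, we estimate $\beta(\Lc,D)$ for $\Lc:=\pi^*\Oc(L)$ and $D:=E_{i,j}$. For $0\leq l<bm$, we have
\begin{align*}
h^0(\Lc^m(-lD))-h^0(\Lc^m(-(l+1)D))&\leq h^0\bigl(D,\Lc^m(-lD)\bigr)\\
&=\mu_i^{-1}\,h^0\bigl(\pi^*E_i,\pi^*\Oc(mL-lE_i)\bigr)\\
&\leq\mu^{-1}\,h^0\bigl(\pi^*E_i,\Lc^{(1+b)m}\bigr).
\end{align*}
The equality holds because the $E_{i,j}$ are disjoint and conjugate. The last inequality holds because $bmL+lE_i$ is base point free, so that its pull-back has a section that is a nonzero divisor on $\pi^*E_i$. When $m$ tends to infinity,
$$h^0(\Lc^m)\sim|Q|\,\frac{(L^\delta)\,m^\delta}{\delta!},\qquad h^0\bigl(\pi^*E_i,\Lc^{(1+b)m}\bigr)\sim|Q|\,\frac{(L^{\delta-1}\cdot E_i)\,((1+b)m)^{\delta-1}}{(\delta-1)!}.$$
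Summing over $l$ and using \eqref{eq:mu}, we obtain $h^0(\Lc^m(-lD))\geq h^0(\Lc^m)/2$ for all $l\leq bm$, once $m$ is large. Therefore $\beta(\Lc,D)\geq b/2$.

We apply the theorem of Ru and Vojta, with $\varepsilon=1/b$, to the lifts of the points of $\Sigma_Z$. It gives
$$m_S(z,E)\leq\frac3b\,h_L(z)+O(1)$$
for all $z\in\Sigma_Z$ outside a proper closed subset. Since $b>3c$, the comparison with \eqref{eq:lower} shows that $h_L$ is bounded on $\Sigma_Z$ outside a proper closed subset. By Northcott's theorem, $\Sigma_Z$ is not dense in $Z$, which is a contradiction.
\end{proof}

\end{document}
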